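\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ent}{\mathsf{ent}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}

\title[Symmetry breaking for hypersingular Riesz gases]{Spontaneous symmetry breaking for weakly anisotropic hypersingular Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

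\begin{document}
\maketitle

\begin{abstract}
We study the minimizers of the free energy `$\beta$-Energy + Entropy' for the repulsive homogeneous kernel $(1+\eps\varphi(x/|x|))|x|^{-s}$, with $d\in\{2,8,24\}$ and $s>d+1$. We prove that a phase transition occurs for arbitrarily small $\eps>0$. For generic $\varphi$ with cubic symmetry and all $\beta\ge C\eps^{-1}\log(1/\eps)$, every equilibrium state has long-range orientational order, the cubic symmetry is broken, and the minimizer is not unique. The particles move freely in space and all defects are allowed. The proof is a contour argument that needs no decay of correlations in the ordered phases. It rests on a stability estimate for the isotropic Riesz energy, which we deduce from universal optimality. The case $\eps=0$ remains open.
\end{abstract}

\section{Introduction and main results}

\subsection{Hypersingular Riesz gases}
Consider particles in $\R^d$ repelling each other through $g(x)=|x|^{-s}$, $s>d$. Hardin, Lebl\'e, Saff and Serfaty \cite{HLSS} proved a large deviation principle for this gas. It shows that the microscopic behavior is governed, after rescaling to unit density, by the minimizers of
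\begin{equation}\label{F}
\cF_\beta(P):=\beta\,\mathbb W(P)+\ent[P|\Pi],\qquad
\mathbb W(P):=\E_P\sum_{x\in X\cap[0,1]^d}\ \sum_{y\in X\setminus\{x\}}g(x-y),
\end{equation}
among stationary point processes $P$ of intensity $1$. Here $\ent[\cdot|\Pi]$ is the specific relative entropy with respect to the Poisson process. The large deviation principle does not say what these minimizers look like. The main question is whether they become ordered at low temperature, and whether a symmetry of $g$ is then broken.

The two ends of the temperature range are better understood. For small $\beta$ the minimizer is unique, by the variational principle \cite{Geo} and low-activity uniqueness \cite{Rue}; see \cite{GJMPPS} for recent bounds and \cite{BL} for the planar Coulomb gas. At zero temperature, the $E_8$ and Leech lattices minimize $\mathbb W$ \cite{CKMRV}, and a recent preprint \cite{OAI} proves the same for the triangular lattice.

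At low positive temperature, we know of no proof of a phase transition for a positive homogeneous kernel in $\R^d$; see the survey \cite{Lew}. Transitions in the continuum have been proved for mixtures \cite{Rue71}, Kac interactions \cite{LMP}, saturated interactions \cite{DR}, specially constructed radial potentials \cite{OAI2}, and hard disks in the hyperbolic plane \cite{BMP}. Orientational order is known in crystal models that prescribe a reference lattice or restrict the defects \cite{HMR,Aum,GT}. The Pirogov--Sinai theory and its continuum versions \cite{PS,Zah,BKL} require each phase to be a weakly dependent perturbation of a ground state. A crystal in the continuum is not of this kind. It can be translated, its phonons are massless, and it may contain dislocations of any size.

In this paper we prove that symmetry is broken at low temperature as soon as the Euclidean norm in $|x|^{-s}$ is perturbed by a generic, arbitrarily small anisotropy. We do not settle the exactly isotropic case: our bound on the transition temperature tends to $0$ with the anisotropy. We also make no claim about positional order.

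\subsection{Assumptions and notation}
Let $d\in\{2,8,24\}$ and $s>d+1$. Let $\Lambda$ be the triangular, $E_8$ or Leech lattice, with covolume $1$ and minimal distance $r_1$, and put $\zeta:=\sum_{v\in\Lambda\setminus0}|v|^{-s}$. We use universal optimality in the following form.
\begin{equation}\label{UO}
\parbox{0.86\textwidth}{For every periodic $X\subset\R^d$ of density $1$ and every $\alpha>0$, the mean over $x\in X$ of $\sum_{y\in X\setminus\{x\}}e^{-\alpha|x-y|^2}$ is at least $\sum_{v\in\Lambda\setminus0}e^{-\alpha|v|^2}$.}
\end{equation}
This is proved in \cite{CKMRV} for $d=8,24$. For $d=2$ it is proved in the preprint \cite{OAI}, on which our planar results therefore depend.

Let $\varphi$ be continuous and even on the unit sphere, with $|\varphi|\le1$, and let
\begin{equation}\label{g}
g(x):=\frac{1+\eps\varphi(x/|x|)}{|x|^s},\qquad 0\le\eps\le\tfrac12 .
\end{equation}
For smooth $\varphi$ and small $\eps$, this is the Riesz kernel $\|x\|^{-s}$ of a norm close to the Euclidean one. We define $\mathbb W$ and $\cF_\beta$ by \eqref{F}, and write $\mathbb W_0$ when $\eps=0$. Minimizers of $\cF_\beta$ exist by compactness and lower semi-continuity, as in \cite{HLSS}.

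An \emph{orientation} is a lattice $a=O\Lambda$ with $O\in O(d)$. Orientations form a compact manifold, on which we set
\[
\Theta(a):=\sum_{v\in a\setminus0}\frac{\varphi(v/|v|)}{|v|^s},\qquad \Theta_*:=\min\Theta,\qquad \cA:=\{a:\Theta(a)=\Theta_*\}.
\]
We assume that \emph{$\cA$ is finite}. Constants $c,C>0$ depend only on $d,s,\varphi$, unless a subscript indicates otherwise.

\subsection{Main results}
Let $D^a(z;X)\in[0,1]$ be the truncated squared distance, in a fixed ball around $z$, from the configuration $X$ to the nearest translate of $a$ (see Section \ref{sec:order}). For stationary $P$, the limit
\[
\overline D{}^a(X):=\lim_{R\to\infty}\fint_{B(0,R)}D^a(z;X)\,dz
\]
exists almost surely by the ergodic theorem.

\begin{theo}[Long-range orientational order]\label{main}
For every sufficiently small $\kappa>0$ there are $\eps_0,C_*>0$ with the following property. If $0<\eps\le\eps_0$, $\beta\ge C_*\eps^{-1}\log(1/\eps)$ and $P$ minimizes $\cF_\beta$, then for $P$-almost every $X$ there is exactly one $a\in\cA$ such that $\overline D{}^a(X)\le\kappa$.
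\end{theo}

Thus a typical configuration looks like a crystal with one and the same orientation in most of the infinite space. It is never a polycrystal in which several orientations occupy comparable volumes.

\begin{coro}[Phase transition]\label{cor}
Let $\mathsf G\subset O(d)$ be a finite group that leaves $\varphi$ invariant and fixes no element of $\cA$. For $\eps,\beta$ as in Theorem \ref{main}, $\cF_\beta$ has at least two minimizers, and no ergodic minimizer is invariant under $\mathsf G$.
\end{coro}

By contrast, the unique minimizer at small $\beta$ has all the symmetries of $g$. The hypotheses of the corollary are easily met.

\begin{prop}\label{examples}
Let $\mathsf G$ be the symmetry group of the cube.
\begin{enumerate}
\item $\mathsf G$ fixes no orientation. The set $\cA$ is finite for $\varphi$ in a dense $G_\delta$ subset of the continuous $\mathsf G$-invariant functions.
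\item For $d=2$, $s>3$ and $g=(1-\eps\cos12\theta)\,r^{-s}$ in polar coordinates, $\cA$ consists of two orientations, exchanged by a quarter turn.
\end{enumerate}
\end{prop}

Our second result concerns the isotropic kernel. The quantity $\cD(z;X)\ge0$, defined in Section \ref{sec:order}, is quadratic in the local strain and is bounded below near every defect.

\begin{theo}[Stability of the ground state]\label{stab}
For every stationary $P$ of intensity $1$,
\[
\mathbb W_0(P)\ge\zeta+c\,\E_P[\cD(0;X)] .
\]
In particular, the minimizers of $\mathbb W_0$ are exactly the stationary random isometric copies of $\Lambda$. For $\eps=0$ and $\beta\ge2$, every minimizer of $\cF_\beta$ satisfies $\E_P[\cD]\le C\beta^{-1}\log\beta$.
\end{theo}

For $d=1$, uniqueness of the stationary ground state is proved in \cite{HLSS}. Uniqueness among periodic configurations for $d=8,24$ is in \cite{CKMRV}; see also \cite{FP} for $d=2$. Stability estimates for other problems appear in \cite{BRR} (sphere packing) and \cite{MS} (planar Coulomb energy). Our proof uses the statement \eqref{UO} only, and not the auxiliary functions through which it is established.

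\subsection{Outline of the method}
We cut space into blocks of side $\ell\gg1/\eps$. A block whose excess energy is below $t\ell^{d-1}$ has a dominant orientation in $\cA$, and neighboring such blocks have the same one (Section \ref{sec:energy}). The other blocks form contours, as in the arguments of Peierls and Pirogov--Sinai.

One must then show that a region enclosed by contours gains at most a small surface term over the true bulk free energy. This is usually done with a cluster expansion, which is not available here. Instead, we observe that two crystals of the same orientation can be joined at an arbitrarily small cost per unit area, whatever their relative position. We paste many copies of the region into a nearly optimal state of the same orientation, and obtain the bound from the optimality of that state (Section \ref{sec:paste}). This works for regions that are mostly ordered. In Section \ref{sec:proof} we select the contours to be removed so that all remaining regions have this property.

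\section{General definitions}

\subsection{Local order}\label{sec:order}
Fix $R_0$ large and $\varrho_*\in(0,1)$ small, depending only on $\Lambda$. Let $L$ be an isometric copy of $\Lambda$. We say that $X$ is \emph{$\varrho$-close} to $L$ in a ball $B$ if some bijection, from a subset of $X$ containing $X\cap B$ to a subset of $L$ containing $L\cap B$, moves every point by at most $\varrho$.

Let $\varrho_R(z)$ be the infimum of such $\varrho$ for $B=B(z,R)$, over all $L$, truncated at $\varrho_*$. Define $\varrho^a_R(z)$ in the same way using only translates of $a$. Put
\begin{gather*}
D:=\varrho_{R_0}^2,\qquad D^a:=(\varrho_{R_0}^a)^2,\qquad D^\cA:=\min_{a\in\cA}D^a,\qquad n(z):=\#(X\cap B(z,1)),\\
J(z):=\sum_{x\in X\cap B(z,1)}\ \sum_{y\in X,\ 0<|x-y|<r_1/2}|x-y|^{-s},\qquad \cD:=D+J .
\end{gather*}
When $\varrho_{R_0}(z)<\varrho_*$, let $o(z)$ be the orientation of a copy that attains the infimum up to a factor $2$, chosen locally and measurably. Otherwise let $o(z)$ be a fixed orientation. The \emph{excess density} is
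\[
\cG(z):=\cD(z)+\eps\big(\Theta(o(z))-\Theta_*\big)\ge0 .
\]

\begin{lem}\label{elem}
\begin{enumerate}
\item $n(z)^2\le C+C\int_{B(z,C)}J$. Hence $\int_En(z)n(z+h)\,dz\le C|E|+C\int J$ for every set $E$ and every $h$.
\item For $R\ge R_0$, $\varrho_R(z)^2\le CR^C\int_{B(z,R+1)}D$. The same holds for $\min_{a\in\cA}\varrho_R^a(z)^2$ with $D^\cA$ in place of $D$.
\item $D^a+D^{a'}\ge c$ for distinct $a,a'\in\cA$. For every $\theta>0$,
\[
D^\cA(z)\le\theta+C_\theta\big(\Theta(o(z))-\Theta_*\big)+C\int_{B(z,2R_0)}D .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cover $B(z,1)$ by cubes of diameter less than $r_1/2$ and count pairs in each cube.

Suppose that two copies of $\Lambda$ are both $\varrho$-close to $X$ in a ball of radius $R_0/2$. Then corresponding bases have the same Gram matrix, because inner products in $\Lambda$ form a discrete set. So the copies differ by an isometry that moves the ball by $O(\varrho)$. For (2), cover $B(z,R)$ by unit cubes, choose in each a point where $D$ is at most its mean, and apply this remark along chains of $O(R)$ cubes. The errors add up to $CR^2$ times the largest local error. If this exceeds $\varrho_*$, there is nothing to prove. Item (3) follows from the same remark, from (2), and from the continuity of $\Theta$.
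\end{proof}

The same remark shows that if $\varrho_R(x)<\varrho_*$ at a particle $x$, the particles of $B(x,R)$ can be labelled as $x_v$, $v\in\Lambda$, with $x_0=x$, in a way that is unique up to $\Aut\Lambda$. We call such a labelling a \emph{chart} at $x$.

\subsection{Entropy}
Let $dX=\sum_N dx_1\cdots dx_N/N!$ be the measure on finite configurations in a bounded set $A$. Its total mass is $e^{|A|}$. For a law $\Xi$ with density $u$, set $S(\Xi):=\int u\log u\,dX$. For stationary $P$, set $S(P):=\ent[P|\Pi]-1\ge-1$.

We use three standard facts \cite{Geo}. The functional $S$ is affine on stationary laws. The restriction $P_A$ to a finite union of cubes of a grid satisfies $S(P_A)\le|A|S(P)$, by the chain rule. Finally, Gibbs' inequality
\begin{equation}\label{gibbs}
\E_\Xi[h]\le S(\Xi)+\log\int e^{h}\,dX
\end{equation}
holds, with equality when $\Xi$ has density proportional to $e^h$.

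\subsection{Enthalpy}\label{sec:enth}
Put $\mu_0:=(1+s/d)\zeta$ and $p_0:=(s/d)\zeta$. Let $\mu=\mu_0+\eps m$ with $|m|\le C$, to be chosen in Section \ref{sec:constants}, and let $p:=p_0-\eps(\Theta_*-m)$. Let $k\ge0$ be a smooth radial bump of mass $1$, scaled to have support in $B(0,w)$. Set
\[
\Phi(x;X):=\sum_{y\in X\setminus\{x\}}g(x-y),\qquad
\fe(z;X):=\sum_{x\in X}k(x-z)\big(\Phi(x;X)-\mu\big)+p .
\]
For $X$ contained in a cube $\square$, let
\[
H(X):=\sum_{x\in X}(\Phi(x;X)-\mu)+p|\square|.
\]
For stationary $P$, let $e(P):=\E_P[\fe(0;X)]$. A superscript $0$ denotes the same objects for $\eps=0$.

If $L$ is a translate of some $a\in\cA$, then $\fe(z;L)=p\,(1-\sum_{v\in L}k(v-z))$. This function is periodic, has mean zero and is $O(w^{-2})$. It is therefore the divergence of a periodic field of the same size, and
\begin{equation}\label{lattice}
\Big|\int_A\fe(z;L)\,dz\Big|+\Big|\int_A\fe^0(z;L)\,dz\Big|\le Cw^{-2}\Per(A).
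\end{equation}
Interactions across a boundary will be estimated by Lemma \ref{elem}(1) and by
\begin{equation}\label{tail}
\int_A\int_{A^c}\frac{\1_{|z-z'|>R}}{|z-z'|^{s}}\,dz'dz\le\Per(A)\int_{|h|>R}|h|^{1-s}dh= C\Per(A)\,R^{d+1-s}.
\end{equation}

\subsection{Blocks}
A \emph{block} is a cube of the grid $\ell\Z^d$, where $\ell\gg w$. Two blocks are adjacent if their closures meet. Connectivity and distance between blocks refer to this relation.

For a union of blocks $V$, let $\#V$ be its number of blocks. Let $\partial V$ consist of the blocks of $V$ adjacent to $V^c$ and the blocks of $V^c$ adjacent to $V$. Put
\begin{gather*}
V^+:=V\cup\partial V,\qquad V^-:=V\setminus\partial V,\qquad \sigma_V(z):=\dist_\infty(z,V^c)-\dist_\infty(z,V),\\
V_r:=\{\sigma_V>r\},\qquad \omega_V(z):=\int_{V^c\cup\partial V}(\ell+|z-z'|)^{-s}dz'.
\end{gather*}
By \eqref{tail},
\begin{equation}\label{omega}
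\omega_V\le C\ell^{d-s},\qquad \int_V\omega_V\le C\ell^{2d-s}\,\#\partial V=o(\ell^{d-1})\,\#\partial V .
\end{equation}
The symbol $\square$ always denotes a large cube made of blocks. We write $o(|\square|)$ for errors that are negligible when $\square$ grows with all other parameters fixed.

\section{Preliminaries on the energy}\label{sec:energy}

\subsection{Stability of the isotropic energy}
For periodic $X$, write $\langle\cdot\rangle$ for the mean over space and $\Av$ for the mean over particles. Let $\rho$ be the density of $X$ and $W:=\rho\Av\Phi^0$ its energy per unit volume.

\begin{prop}\label{periodic}
For every periodic $X$ we have $e^0(X):=W-\mu_0\rho+p_0\ge c\langle\cD\rangle$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Reduction to density one.}
Since $|x|^{-s}=\Gamma(s/2)^{-1}\int_0^\infty e^{-\alpha|x|^2}\alpha^{s/2-1}d\alpha$, \eqref{UO} and scaling give $W\ge\zeta\rho^{1+s/d}$. Hence
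\[
e^0(X)=\big[W-\zeta\rho^{1+s/d}\big]+\zeta\big[\rho^{1+s/d}-(1+s/d)\rho+s/d\big]
\]
is a sum of two nonnegative terms. As $\langle\cD\rangle\le C(1+W)\le C(1+e^0)$, we may assume that $e^0$ is small. Then $\rho$ is close to $1$ and the second term is at least $c(\rho-1)^2$. By Lemma \ref{elem}, the dilate $X'$ of density one satisfies $\langle\cD(X)\rangle\le C\langle\cD(X')\rangle+C(\rho-1)^2$. So we may assume that $\rho=1$.

\smallskip
\textbf{Step 2.} \emph{Pair statistics.}
For a function $u\mapsto f(u)$ on $[0,\infty)$, put
\[
\nu(f):=\Av\sum_{y\ne x}f(|x-y|^2)-\sum_{v\in\Lambda\setminus0}f(|v|^2).
\]
Call $x$ \emph{$R$-regular} if $\varrho_R(x)<\varrho_*$. By Lemma \ref{elem},
\begin{equation}\label{irreg}
\Av\Big[\varrho_R(x)^2+\1_{x\text{ not $R$-regular}}\,\#(X\cap B(x,R))\Big]\le CR^C\langle\cD\rangle .
\end{equation}
For $v\in\Lambda$, let $h(v)$ be the mean over particles $x$ and over charts at $x$ of $|x_v-x|^2-|v|^2$. Particles that are not $(R_0+10|v|)$-regular contribute $0$. The function $h$ is invariant under $\Aut\Lambda$. By \eqref{irreg}, enlarging the radius to $R$ changes $h(v)$ by at most $CR^C\langle\cD\rangle$.

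Apply Euler's quadrilateral identity to $x,x_u,x_{u+v},x_v$. The sum of the squared sides equals the sum of the squared diagonals plus $|x+x_{u+v}-x_u-x_v|^2$, and this last term is $O(\varrho_R(x)^2)$ for $R=R_0+20(|u|+|v|)$. Moving the origin of a chart to a given label is an injective map on pairs (particle, chart). Averaging and using \eqref{irreg} therefore gives
\begin{equation}\label{parall}
|h(u+v)+h(u-v)-2h(u)-2h(v)|\le C(1+|u|+|v|)^C\langle\cD\rangle .
\end{equation}
Every lattice vector can be written as $u+v$ with $|u-v|\le C$. Fix $R_1$ large and set
\[
\delta:=\langle\cD\rangle+\max_{|v|\le R_1}|h(v)|.
\]
Induction on dyadic values of $|v|$ in \eqref{parall} gives $|h(v)|\le C(1+|v|)^C\delta$.

Now split $f$ by a smooth dyadic partition of unity. For the piece at distance $R$, use Taylor's formula at the $CR$-regular particles and \eqref{irreg} at the others. With $\|f\|:=\sup_u(1+u)^{C}(|f|+|f'|+|f''|)$, we obtain
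\begin{equation}\label{expand}
\nu(f)=\sum_{v\ne0}f'(|v|^2)h(v)+O(\|f\|\langle\cD\rangle),\qquad\text{hence}\qquad|\nu(f)|\le C\|f\|\delta .
\end{equation}

\smallskip
\textbf{Step 3.} \emph{Compactness.}
Suppose that the proposition fails. Then there is a sequence of configurations of density one along which $e^0=o(\delta)$. By \eqref{expand}, a subsequence of $\nu/\delta$ converges to a tempered distribution supported in $[0,\infty)$. By \eqref{UO}, $\nu(e^{-\alpha u})\ge0$ for all $\alpha$, while
\begin{equation}\label{laplace}
\int_0^\infty\nu(e^{-\alpha u})\,\alpha^{s/2-1}d\alpha=\Gamma(s/2)\,e^0=o(\delta).
\end{equation}
By Fatou's lemma the limit has zero Laplace transform, so it vanishes. Thus
\begin{equation}\label{small}
\nu(f)=o(\delta)\quad\text{for every Schwartz function $f$ on $[0,\infty)$}.
\end{equation}
Restricting the integral \eqref{laplace} to $\alpha>1$ gives $\nu(f_1)=o(\delta)$, where $f_1(u)=\int_1^\infty e^{-\alpha u}\alpha^{s/2-1}d\alpha$. Up to a Schwartz function, $f_1$ is nonnegative, supported in $u<r_1^2$, and at least $cu^{-s/2}$ for $u\le r_1^2/4$. Hence $\langle J\rangle=o(\delta)$.

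\smallskip
\textbf{Step 4.} \emph{Recognizing the lattice.}
Let $\lambda_0\Lambda$ be the even rescaling of $\Lambda$, namely $A_2$, $E_8$ or the Leech lattice. Put $\mathcal S:=\{u\in2\lambda_0^{-2}\Z:u\ge r_1^2\}$, and let $N_\Lambda$ be the number of minimal vectors. Fix a radius $R$ and let $R'$ be large compared with $R$. Choose a smooth compactly supported $f\ge0$ that vanishes on $\mathcal S$ and is at least $\dist(u,\mathcal S)^2$ for $u\le(4R')^2$. Choose a narrow bump $0\le\chi\le1$ equal to $1$ near $r_1^2$. Set
\[
N(x):=\sum_{y\ne x}\chi(|x-y|^2),\qquad q(x):=\sum_{y\ne x}f(|x-y|^2)+(N_\Lambda-N(x))_+ .
\]
By \eqref{small}, $\Av\sum_yf=o(\delta)$ and $\Av N=N_\Lambda+o(\delta)$. We use that $N_\Lambda$ is the kissing number, and that the optimal kissing configuration is unique \cite[Ch.~13--14]{CS}. The first fact implies $N(x)\le N_\Lambda$ whenever the sum of $f$ over the pairs in $B(x,2r_1)$ is small. With Lemma \ref{elem}(1), this gives $\Av(N-N_\Lambda)_+=o(\delta)$. Hence $\Av q=o(\delta)$.

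We claim that
\begin{equation}\label{recognize}
\varrho_R(x)^2\le C_R\sum_{y\in X\cap B(x,R')}q(y).
\end{equation}
Suppose first that the right-hand side vanishes. By uniqueness of the kissing configuration, the neighbors of $x=0$ are the minimal vectors of a copy of $\Lambda$, say $\Lambda$ itself. These vectors generate $\Lambda$. After multiplication by $\lambda_0$, any other particle in $B(x,R')$ has even squared norm and integer inner products with them. It thus belongs to the dual lattice, and so to the lattice: for $d=8,24$ by unimodularity, and for $d=2$ because the other vectors of $A_2^*$ have nonintegral squared norm. (This argument is in the spirit of \cite{CE}.) Every particle in $B(x,R')$ has all its $N_\Lambda$ neighbors, so $X$ coincides with $\Lambda$ in $B(x,R+1)$.

By compactness, $X$ is close to a copy of $\Lambda$ in this ball whenever the right-hand side of \eqref{recognize} is small. Its mutual distances then differ from those of $\Lambda$ by $O((\sum q)^{1/2})$. They determine the points up to an isometry with an error of the same order, which proves \eqref{recognize}. Averaging, we get $\Av\varrho_R^2=o(\delta)$ for every fixed $R$.

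Next, let $v_0$ be the volume fraction of $\{z:\dist(z,X)>R_2\}$. This set contains a periodic $R_2$-separated subset of density at least $cR_2^{-d}v_0$. Adding that subset to $X$ changes $e^0$ by at most $CR_2^{d-s}-\mu_0$ per new point, plus $C\langle J\rangle$. The result has $e^0\ge0$. For $R_2$ large this forces $v_0=o(\delta)$. At every other point $z$ we have $D(z)\le\varrho_{R_0+R_2}(x)^2$, where $x$ is the nearest particle. Therefore $\langle\cD\rangle=o(\delta)$.

Finally, by \eqref{parall}, every pointwise limit of $h/\delta$ satisfies the parallelogram law. It is a quadratic form invariant under the irreducible group $\Aut\Lambda$, so it is a multiple of $|v|^2$. Taking $f(u)=(u-r_1^2)\chi(u)$ in \eqref{expand} and \eqref{small} shows that the multiple is zero. So $\delta=o(\delta)$, a contradiction.
\end{proof}

\begin{coro}\label{finite}
For every finite $X\subset\square$, $H^0(X)\ge c\int_\square\cD-C\Per(\square)$.
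\end{coro}

\begin{proof}
Repeat $X$ periodically, leaving corridors of a large fixed width $w_0$ between the cubes. By Lemma \ref{elem}(1) and \eqref{tail}, the interaction between copies is at most $C\Per(\square)+Cw_0^{d-s}\int J$ per period. Apply Proposition \ref{periodic} and absorb the last term.
\end{proof}

\subsection{The effect of the anisotropy}

\begin{lem}\label{aniso}
For every $\eta>0$ there is $C_\eta$, which may depend on $w$, such that the following holds for $\ell\ge C_\eta$. For every finite $X$ and every finite union of blocks $A$,
\[
\frac1\eps\int_A(\fe-\fe^0)\ge\int_A\big(\Theta(o(z))-\Theta_*\big)dz-\eta|A|-C_\eta\Big(\int_{A^+}D+\int_{\R^d}J+\Per(A)\Big).
\]
\end{lem}

\begin{proof}
Let $\Phi^\varphi(x)=\sum_{y\ne x}\varphi(\frac{x-y}{|x-y|})|x-y|^{-s}$. The left-hand side equals
\[
\sum_x(\1_A*k)(x)\,(\Phi^\varphi(x)-m)+(m-\Theta_*)|A|.
\]
Cut off $\Phi^\varphi$ smoothly at a distance $R\ge w$, and replace $k$ by the bump $k_R$ of radius $R$. By Lemma \ref{elem}(1), the total error is at most $CR^{d-s}|A|+C_R(\int J+\Per(A))$.

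Take $R$ large. If $\varrho_{3R}(z)$ is small enough, then $\sum_xk_R(x-z)(\Phi^\varphi(x)-m)$ is within $\eta/2$ of $\Theta(o(z))-m$, by the continuity of $\varphi$. By Lemma \ref{elem}(2), the other points of $A$ have measure at most $C_\eta\int_{A^+}D$. At those points the sum is at least $-C_R(1+\int_{B(z,3R)}J)$.
\end{proof}

Apply Corollary \ref{finite} and Lemma \ref{aniso} to $X\cap\square$, take expectations, and let $\square$ grow. For $\eps$ small enough depending on $\eta$, every stationary $P$ satisfies
\begin{equation}\label{statlower}
e(P)\ge c\,\E_P[\cG]-\eta\eps .
\end{equation}

\subsection{Rigidity}
Let $\ell=M/\eps$ and $t>0$. A block $b$ is \emph{active} if $\int_b\cG>t\ell^{d-1}$. The next lemma gives a positive surface tension between orientations, in the presence of arbitrary defects. It is a weak form of the rigidity estimates for incompatible fields in \cite{MSZ,LL}.

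\begin{lem}\label{rigid}
There is $C_1$ with the following property. For all $t,\theta>0$, if $M$ is large enough and no block of $b^+$ is active, then for some $a\in\cA$ every block $b'\subset b^+$ satisfies
\[
\fint_{b'}D^a\le C_1t^{d/(d-1)},\qquad\fint_{b'}(D^\cA+J)\le\theta .
\]
\end{lem}

\begin{proof}
On $b^+$, the mean of $\cD$ is at most $t/\ell$ and the mean of $\Theta(o)-\Theta_*$ is at most $t/M$. The second bound therefore follows from Lemma \ref{elem}(3).

Put $\delta(z)^2:=\int_{B(z,10R_0)}D$. Near a point where $\delta$ is small, choose for each $z'$ an isometry $I_{z'}$ that maps the lattice fitted at $z'$ onto $\Lambda$. We can choose all these isometries within $C\delta$ of each other. Let
\[
\Psi(z):=\int k_1(z-z')I_{z'}(z)\,dz',
\]
where $k_1$ is the bump of radius $1$. Another choice composes $\Psi$ with an isometry preserving $\Lambda$. Write $\nabla\Psi=O(\mathrm{Id}+\Sigma)$, with $O$ orthogonal and $\Sigma$ symmetric. Then $\Sigma$ and the orientation $\tilde o:=O^T\Lambda$ do not depend on the choice, and
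\[
|\Sigma|+|\nabla\Sigma|+|\nabla O|+\dist(\tilde o,o)\le C\delta.
\]
Let $A_l:=O^T\partial_lO$, which is antisymmetric. Since $\nabla\Psi$ is curl-free,
\[
(A_l)_{ij}-(A_j)_{il}=\partial_j\Sigma_{il}-\partial_l\Sigma_{ij}+O(\delta^2).
\]
A tensor that is antisymmetric in $(i,j)$ and symmetric in $(j,l)$ vanishes. Hence
\[
(A_l)_{ij}=\partial_j\Sigma_{il}-\partial_i\Sigma_{jl}+O(\delta^2).
\]

For $a\in\cA$, let $\psi_a$ be a smooth function of the orientation, equal to $1$ near $a$ and to $0$ near the rest of $\cA$. Then $\partial_l\psi_a(\tilde o)$ is a linear combination of the $(A_l)_{ij}$, with coefficients that are smooth functions of $\tilde o$. Move the derivatives off $\Sigma$. Then multiply by a Lipschitz cutoff that vanishes where $\delta$ is not small, and equals $1$ outside a set of measure $C\int D$. We obtain bounded functions $u_a$ such that
\[
\nabla u_a=\operatorname{div}U_a+U_a',\qquad \int|U_a|^2+\int|U_a'|\le Ct\ell^{d-1}
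\]
in $b^+$, except in a boundary strip of bounded width.

Suppose that the first bound of the lemma fails along a sequence with $M\to\infty$, and rescale $b^+$ by $1/\ell$. Then $U_a\to0$ in $L^2$, and the rescaled $U'_a$ has mass at most $Ct$. So $\nabla u_a$ is locally precompact in $W^{-1,q}$ for $1<q<d/(d-1)$. By the Ne\v cas inequality, $u_a$ is precompact in $L^1$. Since $\Theta(o)-\Theta_*$ and $D$ tend to $0$ in mean, the limits of the $u_a$ are the indicators of a partition of the cube, and the perimeters are at most $Ct$. By the relative isoperimetric inequality, one set of this partition fills the cube up to a volume $Ct^{d/(d-1)}$. On that set $D^a\to0$ in mean. This is a contradiction if $C_1$ is large.
\end{proof}

We call $a$ the \emph{label} of $b$. For small $t$, Lemma \ref{elem}(3) shows that the label is unique, and that adjacent labelled blocks have the same label.

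\section{Cutting and pasting}\label{sec:paste}

\subsection{Completing a configuration by a lattice}
Below, $\fint dr$ denotes the mean over $r\in[-\ell/4,\ell/4]$.

\begin{lem}\label{cut}
For every $\kappa>0$ there are $w\ge\kappa^{-1}$ and $C_\kappa\ge1$ such that the following holds for $\ell$ large and $\eps$ small, depending on $\kappa$.

Let $V$ be a union of blocks with $\#\partial V<\infty$. To each component of $V^c$, attach a translate of a lattice in $\cA$. Assume that components meeting or touching a common block $b$ carry the same lattice, and call its orientation $a_b$. Then for every $X$ there are configurations $Y_r$, equal to $X$ in $V_r$ and to the attached lattices in $\{\sigma_V<r-2w\}$, such that
\begin{multline}\label{cutbound}
\fint dr\int_{V^+}\big(\fe(z;Y_r)-\1_{V_r}(z)\fe(z;X)\big)dz\\
\le\ell^{d-1}\sum_{b\subset\partial V}\Big(\kappa+C\fint_bD^{a_b}+C_\kappa\fint_b(D^\cA+J)\Big)+C_\kappa\int_V\omega_VJ .
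\end{multline}
On the right-hand side, all functions are evaluated on $X$. The constant $C$ does not depend on $\kappa$.
\end{lem}

\begin{proof}
We choose $w$ large, then $W\gg w^2$, then $\varrho$ small.

\smallskip
\textbf{Step 1.} \emph{Construction.}
Let $y:=r-\sigma_V$ be the height above the surface $\partial V_r$. Outside a set of area $O(W\ell^{d-2})$ per block, tile this surface by flat $(d-1)$-cubes of side $W$, called cells, on whose $3W$-neighborhoods $y$ is affine. Let $L$ be the lattice attached near a given cell. We distinguish three types of cell, according to $X$ in a ball containing the $2W$-neighborhood of the cell.
\begin{itemize}
\item Type I: $X$ is $\varrho$-close to $L+\xi$ for some $\xi$. We may take $|\xi|\le C$.
\item Type II: $X$ is $\varrho$-close to a translate $L'$ of another element of $\cA$.
\item Type III: neither of these holds.
\end{itemize}
The configuration $Y_r$ contains $X\cap V_r$ and $L\cap\{y>2w\}$. It also contains the following points above each cell, staying at a fixed large distance from the lateral boundary of the cell.

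For type I, put $\Psi(v):=v+\vartheta(y(v)/w)\xi$, where $\vartheta$ is smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We add the points $\Psi(v)$ with $v\in L$ and $-w\le y(v)\le2w$, except when the particle of $X$ matched with $v+\xi$ lies in $V_r$. For type II, we add $L\cap\{r_1<y\le2w\}$. For type III we add nothing. No new point lies within $r_1/2$ of another point.

\smallskip
\textbf{Step 2.} \emph{Two model configurations.}
For type I, let $Y^*:=\Psi(L)$ in the whole space. Put $E(F):=\sum_{v\in L-L,\,v\ne0}|Fv|^{-s}$. Since $|\nabla^2\Psi|\le Cw^{-2}$ and $\sum|v|^{1-s}<\infty$, we have $\Phi^0(\Psi(v);Y^*)=E(\nabla\Psi(v))+O(w^{-2})$. Replacing a Riemann sum by an integral gives
\[
\fe^0(z;Y^*)=\int k(\Psi(v)-z)\big[E(\nabla\Psi)-\mu_0+p_0\det\nabla\Psi\big]dv+O(w^{-2}).
\]
The function $E(F)-\mu_0+p_0\det F$ vanishes at $F=\mathrm{Id}$. So does its derivative, because $\sum|v|^{-s-2}v\otimes v=(\zeta/d)\,\mathrm{Id}$. As $|\nabla\Psi-\mathrm{Id}|\le C/w$, we get $\fe(z;Y^*)\le C(w^{-2}+\eps)$.

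For type II, let $Y^*:=(L'\cap\{y<0\})\cup(L\cap\{y>r_1\})$. Here $\Phi^0(x)\le\zeta+C(1+|y(x)|)^{d-s}$ and $\sum_xk(x-z)=1+O(1/w)$. Hence $\fe(z;Y^*)\le C(w^{-1}+\eps)$. For this type we may assume, after an arbitrarily small shift of the cut, that $Y_r$ is close to $Y^*$. In general it is close to a configuration of the same form whose points of $L'$ within $\varrho$ of the cut are kept or omitted, and the same bound holds.

\smallskip
\textbf{Step 3.} \emph{The layer $|y|\le5w$.}
Let $J_r:=J(\cdot\,;X\cap V_r)*(1+|\cdot|)^{-s}$. By Lemma \ref{elem}(1), we always have $\fe(z;Y_r)\le C+C_\kappa J_r(z)$. Suppose that $z$ lies above a cell of type I or II, at lateral distance at least $\sqrt W$ from its boundary. Then $Y_r$ is $\varrho$-close to $Y^*$ in $B(z,\sqrt W/2)$, so
\[
\fe(z;Y_r)\le\fe(z;Y^*)+C\varrho+CW^{(d-s)/2}+C_\kappa J_r(z).
\]
Apart from the $J_r$ terms, the integral over the layer is thus at most
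\[
Cw^{-1}+Cw\big(\eps+\varrho+W^{-1/2}+W/\ell\big)
\]
per unit area, plus $C$ times the area of the cells of type II, plus $Cw$ times the area of the cells of type III. The displayed quantity can be made smaller than any multiple of $\kappa$.

Around a cell of type II we have $D^{a_b}\ge c$. So the mean over $r$ of the total area of these cells is at most $C\ell^{-1}\sum_b\int_bD^{a_b}$. Around a cell of type III we have $\int D^\cA\ge1/C_\kappa$, by Lemma \ref{elem}(2). So their mean area is at most $C_\kappa\ell^{-1}\sum_b\int_bD^\cA$.

\smallskip
\textbf{Step 4.} \emph{Outside the layer.}
Where $y<-5w$, the difference $\fe(Y_r)-\fe(X)$ is at most the interaction with the new points, since $g>0$. Where $y>5w$, the difference $\fe(Y_r)-\fe(L)$ is at most the interaction with $Y_r\setminus L$, and the integral of $\fe(L)$ is bounded by \eqref{lattice}. By Lemma \ref{elem}(1) and \eqref{tail}, these regions contribute at most $C(w^{d+1-s}+w^{-2})\ell^{d-1}\#\partial V+C\int_{\{y>-5w\}}J_r$.

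Finally, since $s>d+1$,
\[
\fint dr\int_{\{y>-5w\}}J_r\le\frac{C_\kappa}\ell\int_{\partial V}J+C\int_V\omega_VJ .
\]
Adding all the contributions proves \eqref{cutbound}.
\end{proof}

\subsection{Choice of the constants}\label{sec:constants}
Given a small $\kappa$, define $t$ by $\kappa=t^{1+1/(2d)}$. Then
\[
C_1t^{d/(d-1)}\le\kappa/2\qquad\text{and}\qquad\kappa\ll t .
\]
Take $w$ and $C_\kappa$ from Lemma \ref{cut}. Put $\theta:=\kappa/C_\kappa$, and take $M$ from Lemma \ref{rigid}. Next choose $\eta$ small and $C_*$ large, so that
\[
\gamma:=\eta+\frac{\log\beta}{\beta\eps}
\]
satisfies $\gamma M\le\kappa^2$ and is small in terms of $\theta$. Finally take $\eps_0$ small, so that $\ell=M/\eps$ is large. We record that
\begin{equation}\label{negl}
\kappa^{-1}\gamma\eps\,\ell^d\le\kappa\,\ell^{d-1}.
\end{equation}
Errors of size $\gamma\eps/\kappa$ per unit volume are thus harmless in boundary blocks.

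For $a\in\cA$, let $P_a$ be the stationary process obtained by translating $a$ at random and displacing each point independently and uniformly in a ball of radius $1/\beta$. Then
\[
\mathbb W(P_a)\le\zeta+\eps\Theta_*+C/\beta,\qquad S(P_a)\le C\log\beta,\qquad \E_{P_a}[D^a]\le\beta^{-2}.
\]

The infimum of $\cF_\beta$ at intensity $\rho$ is a finite convex function of $\rho>0$, because $\cF_\beta$ is affine. Let $\beta\mu$ be a subgradient at $\rho=1$. Then every minimizer $P$ of $\cF_\beta$ at intensity $1$ also minimizes
\[
G(P):=\beta e(P)+S(P)
\]
among \emph{all} stationary processes. Dilating $P$ to intensity $\rho$ turns $\cF_\beta$ into
\[
\beta\rho^{1+s/d}\mathbb W(P)+\rho\,\ent[P|\Pi]+\rho\log\rho+1-\rho .
\]
Differentiating at $\rho=1$ gives $\mu=(1+s/d)\mathbb W(P)+\beta^{-1}\ent[P|\Pi]$. Corollary \ref{finite} gives $\mathbb W(P)\ge(1-\eps)\zeta$, and $\cF_\beta(P)\le\cF_\beta(P_a)$. Hence $|\mu-\mu_0|\le C\eps$, as required in Section \ref{sec:enth}.

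Let $\mathfrak f:=\min G$. By \eqref{statlower} and comparison with $P_a$,
\begin{equation}\label{fbound}
|\mathfrak f|\le C\beta\gamma\eps .
\end{equation}

\subsection{The free energy of a mostly ordered region}
Let $V$ be a finite union of blocks and $a\in\cA$. For a finite configuration $Y\subset V^-$, define
\[
F_{V,a}(Y):=\sup_L\ \inf_{Y'}\int_{V^+}\fe(z;Y')\,dz,\qquad T_V(Y):=C_\kappa\int_V\omega_V(z)J(z;Y)\,dz .
\]
Here $L$ runs over the translates of $a$, and $Y'$ over the configurations equal to $Y$ in $V^-$ and to $L$ in $\{\sigma_V<-\ell/2\}$. Let $\mathcal Y_{V,a}$ be the set of $Y$ such that
\[
\int_VD^a(z;Y)\,dz\le\kappa|V|+2\ell^d\#\partial V.
\]

\begin{prop}\label{nogain}
For every $V$ and $a$,
\[
\int_{\mathcal Y_{V,a}}e^{-\beta F_{V,a}(Y)+\beta T_V(Y)}dY\le\exp\big(-\mathfrak f|V|+C\kappa\beta\ell^{d-1}\#\partial V\big).
\]
\end{prop}

The important point is that the volume term is the exact free energy $\mathfrak f$, with no error.

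\begin{proof}
\textbf{Step 1.} \emph{A constrained problem.}
The function $x\mapsto\mathfrak f_a(x):=\inf\{G(P):\E_PD^a\le x\}$ is convex and nonincreasing. For $x\ge\kappa/2$ it lies between $\mathfrak f$ and $G(P_a)\le C\log\beta$. Let $-\lambda$ be a subgradient at $\kappa$, and put $\mathfrak f^*:=\mathfrak f_a(\kappa)+\lambda\kappa$. Then
\begin{equation}\label{lagr}
0\le\lambda\le C\beta\gamma\eps/\kappa,\qquad G(P)+\lambda\E_PD^a\ge\mathfrak f^*\quad\text{for all stationary }P .
\end{equation}
For $0<\iota<1$, choose $Q$ with $\E_QD^a\le\kappa$ and $G(Q)\le\mathfrak f_a(\kappa)+\iota$. By \eqref{statlower}, each of $|e(Q)|$, $|S(Q)|/\beta$ and $\E_Q\cG$ is at most $C\gamma\eps$. By Lemma \ref{elem}(3), $\E_Q[D^\cA+J]\le\theta$.

Set
\[
Z:=\int\exp\Big(-\beta F_{V,a}(Y)+\beta T_V(Y)-\lambda\int_VD^a(z;Y)\,dz\Big)dY .
\]
We shall prove that
\begin{equation}\label{Zbound}
\log Z\le-\mathfrak f^*|V|+C\kappa\beta\ell^{d-1}\#\partial V .
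\end{equation}
The proposition follows from this, from \eqref{negl}, and from $\mathfrak f^*-\lambda\kappa\ge\mathfrak f$.

\smallskip
\textbf{Step 2.} \emph{A moment bound.}
Adding a particle $x$ to $Y$ raises $F_{V,a}$ by at least $\Phi(x;Y)-\mu$. It raises $T_V$ by at most $CC_\kappa\ell^{d-s}\Phi(x;Y)$, and changes $\int D^a$ by at most $C$. So the integrand of $Z$ is multiplied by at most $e^{-\beta\Phi(x;Y)/2+C\beta}$. In particular $Z<\infty$; let $\Xi_V$ be the associated probability measure.

For a large constant $C_2$, this bound gives
\[
\E_{\Xi_V}\sum_{x\in Y\cap B(z,1)}\Phi(x;Y)\1_{\Phi(x;Y)\ge C_2}\le C\sup_{u\ge C_2}ue^{-\beta u/4}\le C .
\]
The particles with $\Phi<C_2$ are uniformly separated. Hence $\E_{\Xi_V}[J(z)+n(z)^2]\le C$ for all $z$. By \eqref{omega}, $\E_{\Xi_V}T_V\le\kappa\ell^{d-1}\#\partial V$.

\smallskip
\textbf{Step 3.} \emph{Pasting.}
In a large cube $\square$, place $N$ well separated translates $V_i$ of $V$, along a fixed sublattice of $\ell\Z^d$. Thus $N$ is proportional to $|\square|$. Let $U:=\square\setminus\bigcup_i(V_i^+)^+$, and write
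\[
\mathcal E:=\kappa\ell^{d-1}N\#\partial V+o(|\square|).
\]
Sample independently $Y_i\subset V_i^-$ from $\Xi_{V_i}$, a configuration $X$ from $Q$, and a uniform $r$.

Complete each $Y_i$ to a nearly optimal $Y_i'$ in the definition of $F_{V_i,a}$, with $L=a$. We may assume that the freely chosen particles satisfy $\Phi\le\mu$, since deleting any other one lowers the energy. They are then uniformly separated. Complete $X$ outside $U_r$ by Lemma \ref{cut}, with the same lattice $L$. The expectation of the right-hand side of \eqref{cutbound} is at most $C\mathcal E$.

Let $\hat Y\subset\square^+$ coincide with these completions in the disjoint sets $V_i^+$ and $U^+$, and with $L$ elsewhere. In each of these sets, the nearest point where $\hat Y$ contains additional particles is at distance at least $\ell/2$. Moreover $\E\,n(z;\hat Y)^2\le C$ everywhere. So \eqref{lattice}, \eqref{tail} and \eqref{negl} give
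\begin{equation}\label{energyhat}
\E H(\hat Y)\le N\E_{\Xi_V}F_{V,a}+e(Q)|U|+C\mathcal E .
\end{equation}

\smallskip
\textbf{Step 4.} \emph{Entropy and conclusion.}
Keep the part $X_0$ of $\hat Y$ that lies in $U^-\cup\bigcup_iV_i^-$. In the rest of $\square^+$, replace $\hat Y$ by a near-minimizer of $H$ given $X_0$, chosen as a measurable function of $X_0$. Again its particles may be assumed to satisfy $\Phi\le\mu$. So there are at most $C\ell^dN\#\partial V+o(|\square|)$ of them.

Displace each of these particles independently and uniformly in a cube of side $1/\beta$ that contains it and lies in its block. This costs at most $C/\beta$ in energy and $C\log\beta$ in entropy per particle. By \eqref{negl}, the resulting law $\Xi$ still satisfies \eqref{energyhat}, and
\begin{align*}
S(\Xi)&\le NS(\Xi_V)+S(Q)|U|+C\beta\mathcal E,\\
\lambda\,\E_\Xi\int_\square D^a&\le N\lambda\,\E_{\Xi_V}\int_VD^a+\lambda\kappa|U|+C\beta\mathcal E .
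\end{align*}
Tile space by independent copies of $\Xi$, with corridors of width $1$, and translate at random. The copies interact through a term $o(|\square|)$, since $\E\,n^2\le C$. Now apply \eqref{lagr} to this stationary process, and use the equality case of \eqref{gibbs} for $\Xi_V$. We get
\[
\mathfrak f^*|\square|\le-N\log Z+(\mathfrak f^*+\iota)|U|+C\beta\mathcal E .
\]
We have $|\square|-|U|=N|V|+O(N\ell^d\#\partial V)$ and $|\mathfrak f^*|\le C\beta\gamma\eps$. Divide by $N$, let $\square$ grow, and then let $\iota\to0$. This proves \eqref{Zbound}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Contours}
A block is \emph{bad} if it is within distance $3$ of an active block, and \emph{good} otherwise. A \emph{contour} is a connected component of bad blocks. Its \emph{diameter} is the side, counted in blocks, of the smallest cube containing it. A contour \emph{surrounds} the finite components of its complement. If one contour surrounds another, it has the larger diameter.

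All good blocks, and all blocks adjacent to them, have labels. The exterior boundary of a finite contour is a connected set of good blocks \cite{Tim}. Therefore a path of blocks can be diverted around a finite contour without changing the label.

Let $X\subset\square$ be finite. All blocks outside $\square$ are active, so there is one infinite contour. For a union of contours $\Gamma$, the notation $\#\Gamma$ counts only blocks in $\square$. Fix an integer $k_0\ge1$, and let $\Gamma_0$ be the union of the contours of diameter at least $k_0$, including the infinite one.

We enlarge $\Gamma_0$ as follows. Call a component $V$ of the complement \emph{crowded} if, for some $j$, it contains at least $\frac\kappa4\,j^{-d-2}\,\#V$ contours of diameter $j$. In that case, take the smallest such $j$ and add all contours in $V$ of diameter at least $j$. Repeat the procedure in the new components until none is crowded. Let $\Gamma$ be the result.

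Let $V$ be a component of $\Gamma^c$. No contour contained in $V$ surrounds a contour of $\Gamma$, because it would have a larger diameter and would have been added as well. So the blocks of $\partial V$, and the good blocks of $V$ that no contour in $V$ surrounds, all have the same label $a(V)$. The remaining blocks of $V$ number at most $\frac\kappa4\#V\sum_j j^{-2}\le\frac\kappa2\#V$. Hence $\int_VD^{a(V)}\le\kappa|V|$, and
\begin{equation}\label{inY}
X\cap V^-\in\mathcal Y_{V,a(V)} .
\end{equation}

\subsection{The Peierls bound}

\begin{prop}\label{peierls}
There is $c_2>0$ such that, with $A:=c_2t\beta\ell^{d-1}$, the set of configurations with a given $\Gamma$ and given labels $a(V)$ satisfies
\[
\int e^{-\beta H(X)}dX\le\exp\big(-\mathfrak f|\square|-4A\,\#\Gamma+o(|\square|)\big).
\]
The error term does not depend on $\Gamma$ or on the labels.
\end{prop}

\begin{proof}
Write $\mathcal E:=\kappa\ell^{d-1}\#\Gamma+o(|\square|)$, and note that $\sum_V\#\partial V\le C\#\Gamma$. For each $r$, the sets $V_r$ and $\Gamma_{-r}$ partition $\R^d$ up to a null set. So
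\[
H(X)=\sum_V\int_{V_r}\fe(X)+\int_{\Gamma_{-r}\cap\square^+}\fe(X)+o(|\square|).
\]
We average over $r$. By Lemma \ref{rigid}, every block of $\partial\Gamma$ contributes at most $C\kappa\ell^{d-1}$ to the sum in \eqref{cutbound}. Applying Lemma \ref{cut} to each $V$, for each translate of $a(V)$, gives
\begin{equation}\label{bulk}
\sum_V\fint dr\int_{V_r}\fe(X)\ge\sum_V\big(F_{V,a(V)}-T_V\big)(X\cap V^-)-C\mathcal E .
\end{equation}
Here we used that $J(\cdot\,;X)$ and $J(\cdot\,;X\cap V^-)$ differ in $V$ only on inactive blocks near $\partial V$.

Next apply Lemma \ref{cut} to $\Gamma$, filling each $V$ with the lattice $a(V)$. It yields configurations $Y_r\subset\square$ that coincide with $X$ around every active block of $\Gamma$. For these, Corollary \ref{finite} gives
\[
\int_{\square}\fe^0(Y_r)\ge c\int_\square\cD(Y_r)-o(|\square|),
\]
up to the energy of particles within distance $w$ of the boundary of $\square$; we include it by integrating $\fe^0$ over $\square^+$ instead. In the $\ell/2$-neighborhood of $V^-$, the configuration $Y_r$ is a perfect lattice. Thus \eqref{lattice} and \eqref{tail} give
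\[
\sum_V\int_{V^-}\fe^0(Y_r)\le C\mathcal E+C\ell^{d-s}\int J(Y_r).
\]
We subtract this, and apply Lemma \ref{aniso} on $\Gamma^+\cap\square^+$. The term $\eps\eta|\Gamma^+\cap\square^+|$ is at most $C\mathcal E$ by \eqref{negl}. The terms in $D$ and $J$ are absorbed because $\eps$ is small and $\ell$ is large. We obtain
\[
\int_{\Gamma^+\cap\square^+}\fe(Y_r)\ge c\int_{\Gamma^+\cap\square}\cG(Y_r)-C\mathcal E .
\]
The term $C_\kappa\int_\Gamma\omega_\Gamma J$ in \eqref{cutbound} is absorbed in the same way, by \eqref{omega}. Up to blocks near the boundary of $\square$, at least a fraction $7^{-d}$ of the blocks of $\Gamma$ are active. Therefore
\begin{equation}\label{contour}
\fint dr\int_{\Gamma_{-r}\cap\square^+}\fe(X)\ge ct\ell^{d-1}\#\Gamma-C\mathcal E .
\end{equation}

Add \eqref{bulk} and \eqref{contour}. The resulting lower bound for $H(X)$ depends on $X$ only through the configurations $X\cap V^-$. We integrate over these using \eqref{inY} and Proposition \ref{nogain}. The integral over the rest of $X$ contributes at most $\exp(C\ell^d\#\Gamma)$. By \eqref{fbound}, replacing $\sum_V|V|$ by $|\square|$ costs a factor $\exp(C\beta\gamma\eps\ell^d\#\Gamma)$. By \eqref{negl}, both factors are at most $e^{C\beta\mathcal E}$. Since $\kappa\ll t$, the proposition follows.
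\end{proof}

By our choice of constants, $A$ is as large as we wish in terms of $\kappa$.

\begin{lem}\label{sum}
We have
\[
\int e^{-\beta H(X)+A\#\Gamma_0}\,dX\le\exp\big(-\mathfrak f|\square|+e^{-Ak_0/2}\,\#\square+o(|\square|)\big).
\]
\end{lem}

\begin{proof}
There are at most $C^j$ connected sets of $j$ blocks containing a given block. So if $\Gamma'$ runs over the subsets of a region $V$ whose components all have at least $j$ blocks,
\begin{equation}\label{animals}
\sum_{\Gamma'}e^{-A'\#\Gamma'}\le\exp\big(e^{-A'j/2}\,\#V\big)\qquad\text{for $A'$ large}.
\end{equation}

For a region $V$, let $Z_j(V)$ be the sum of $e^{-2A\#\Gamma''}$ over all sets $\Gamma''$ that the enlargement procedure can add in $V$, when the contours in $V$ have diameter less than $j$. The empty set is included. We claim that $Z_j(V)\le2$, and argue by induction on $j$.

A first addition $\Gamma'$, made with threshold $i<j$, has components of at least $i$ blocks and satisfies
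\[
\#\Gamma'\ge\max\big(i,\ \tfrac\kappa4i^{-d-1}\#V\big).
\]
It creates at most $3^d\#\Gamma'$ components, in which all contours have diameter less than $i$. By induction each contributes a factor at most $2$, so $\Gamma'$ has total weight at most $e^{-A\#\Gamma'}$. Using \eqref{animals} with $A'=A/2$, we get
\[
Z_j(V)\le1+\sum_{i\ge1}e^{-Ai/4}\exp\Big(\#V\big(e^{-Ai/4}-\tfrac{A\kappa}{16}i^{-d-1}\big)\Big)\le2 .
\]

Now sum the bound of Proposition \ref{peierls}. The labels can be chosen in at most $e^{A\#\Gamma}$ ways. Summing over the additions gives a factor $2$ for each component of $\Gamma_0^c$. What remains is at most $\sum_{\Gamma_0}e^{-A\#\Gamma_0}$, to which \eqref{animals} applies with $j=k_0$.
\end{proof}

\subsection{Conclusion}
Let $P$ minimize $G$. Since $g>0$,
\[
\beta\,\E_PH(X\cap\square)+S(P_\square)\le\mathfrak f|\square|.
\]
By \eqref{gibbs} and Lemma \ref{sum},
\[
A\,\E_P\#\Gamma_0\le e^{-Ak_0/2}\#\square+o(|\square|).
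\]
Whether a block belongs to a contour of diameter at least $k_0$ is a local event. By stationarity, its probability is at most $e^{-Ak_0/2}$, for every $k_0$.

Hence all contours of $X$ are finite almost surely, and each block is surrounded by finitely many of them. The probability that a given block is bad or surrounded is at most $\sum_j(2j+1)^de^{-Aj/2}\le\kappa/4$. All the other blocks share one label $a$, and the mean of $D^a$ on each of them is at most $\kappa/2$. By the ergodic theorem and Markov's inequality, the translation-invariant event
\[
\mathcal O:=\Big\{\min_{a\in\cA}\overline D{}^a(X)\le\kappa\Big\}
\]
has positive probability. This holds for every minimizer of $G$.

Suppose that $P(\mathcal O)<1$. Since $G$ is affine, $P(\cdot\,|\,\mathcal O^c)$ is again a minimizer of $G$, and it gives probability zero to $\mathcal O$. This is a contradiction, so $P(\mathcal O)=1$. The orientation $a$ is unique by Lemma \ref{elem}(3). Every minimizer of $\cF_\beta$ minimizes $G$, so Theorem \ref{main} is proved. \qed

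\section{Additional proofs: Corollary \ref{cor}, Proposition \ref{examples} and Theorem \ref{stab}}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $a(X)$ be the orientation given by Theorem \ref{main}. It is translation invariant, and $a(\sigma X)=\sigma a(X)$ for $\sigma\in\mathsf G$. Under an ergodic minimizer it is constant, and this constant is not fixed by $\mathsf G$. So that minimizer is not $\mathsf G$-invariant.

Now take any minimizer, and write it as $\sum_ac_aP^a$ by conditioning on $a(X)$. Choose a set $\cA_0$ of representatives of the orbits of $\mathsf G$ in $\cA$, and elements $\sigma_a\in\mathsf G$ with $\sigma_aa\in\cA_0$. The process $P':=\sum_ac_a\sigma_aP^a$ has the same intensity, energy and entropy, so it is a minimizer. Under $P'$ we have $a(X)\in\cA_0$ almost surely. Every orbit has at least two elements, so $\sigma P'\ne P'$ for some $\sigma\in\mathsf G$.
\end{proof}

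\begin{proof}[Proof of Proposition \ref{examples}]
(1) The triangular lattice has no rotation of order four. Mirrors of $E_8$ meet at $60$ or $90$ degrees, whereas the cube has mirrors meeting at $45$ degrees. The Leech lattice has no orientation-reversing symmetry \cite{CS}. So $\mathsf G$ fixes no orientation.

The map $\varphi\mapsto\Theta_*$ is concave and Lipschitz on the separable Banach space of continuous $\mathsf G$-invariant functions. By Mazur's theorem it is G\^ateaux differentiable on a dense $G_\delta$ set. At such a point, all $a\in\cA$ define the same linear functional, and hence the same finite measure
\[
\sum_{\sigma\in\mathsf G}\ \sum_{v\in a\setminus0}|v|^{-s}\delta_{\sigma v/|v|}.
\]
The directions of the minimal vectors of $a$ are atoms of mass at least $r_1^{-s}$. There are finitely many such atoms, and these directions determine $a$. So $\cA$ is finite.

(2) Rescale so that $r_1=1$, and let $\alpha$ be the argument of a minimal vector, modulo $60$ degrees. Then $\Theta=-E\cos12\alpha$, where $E=\sum|v|^{-s}\cos(12\arg v)$ is computed at $\alpha=0$. The vectors of length $1$, $\sqrt3$ and $2$ have cosine $1$, so they contribute more than $6$. The others have length at least $\sqrt7$. Comparing with an integral over their Voronoi cells bounds their contribution by
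\[
\frac{4\pi}{\sqrt3}\int_{\sqrt7-2/\sqrt3}^\infty\frac{u+1/\sqrt3}{u^3}\,du<6 .
\]
So $E>0$, and the minimizers are $\alpha=0$ and $\alpha=30$ degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
At intensity one, $\E_PH^0(X\cap\square)\le(\mathbb W_0(P)-\zeta)|\square|$. The inequality follows from Corollary \ref{finite} by letting $\square$ grow. If $\E_P\cD=0$, then $X$ is almost surely an isometric copy of $\Lambda$, by Lemma \ref{elem}(2). Conversely, every such process has energy $\zeta$. The last assertion follows by comparison with $P_a$, for which $\cF_\beta\le\beta\zeta+C\log\beta$ when $\beta$ is large; for bounded $\beta$, compare with a fixed process of finite free energy.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aum} S.~Aumann, Spontaneous breaking of rotational symmetry with arbitrary defects and a rigidity estimate, J. Stat. Phys. 160 (2015).
\bibitem{BRR} K.~J.~B\"or\"oczky, D.~Radchenko, J.~P.~G.~Ramos, A quantitative stability result for the sphere packing problem in dimensions 8 and 24, J. Reine Angew. Math. (2024).
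\bibitem{BL} J.~Boursier, T.~Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
\bibitem{BMP} L.~Bowen, M.~Michelen, W.~Perkins, A phase transition for the hard sphere model on the hyperbolic plane, arXiv:2607.23873.
\bibitem{BKL} J.~Bricmont, K.~Kuroda, J.~L.~Lebowitz, First order phase transitions in lattice and continuous systems: extension of Pirogov--Sinai theory, Comm. Math. Phys. 101 (1985).
\bibitem{CE} H.~Cohn, N.~Elkies, New upper bounds on sphere packings I, Ann. of Math. 157 (2003).
\bibitem{CKMRV} H.~Cohn, A.~Kumar, S.~D.~Miller, D.~Radchenko, M.~Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, Ann. of Math. 196 (2022).
\bibitem{CS} J.~H.~Conway, N.~J.~A.~Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.
\bibitem{DR} D.~Dereudre, C.~Renaud-Chan, First-order phase transition for Gibbs point processes with saturated interactions, arXiv:2602.11078.
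\bibitem{FP} M.~Faulhuber, P.~Petersen, Uniqueness of the hexagonal lattice's universal optimality, arXiv:2611.06278.
\bibitem{Geo} H.-O.~Georgii, Large deviations and the equivalence of ensembles for Gibbsian particle systems with superstable interaction, Probab. Theory Related Fields 99 (1994); The equivalence of ensembles for classical systems of particles, J. Stat. Phys. 80 (1995).
\bibitem{GT} A.~Giuliani, F.~Theil, Long range order in atomistic models for solids, J. Eur. Math. Soc. 24 (2022).
\bibitem{GJMPPS} A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins, L.~Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.
\bibitem{HLSS} D.~P.~Hardin, T.~Lebl\'e, E.~B.~Saff, S.~Serfaty, Large deviation principles for hypersingular Riesz gases, Constr. Approx. 48 (2018).
\bibitem{HMR} M.~Heydenreich, F.~Merkl, S.~Rolles, Spontaneous breaking of rotational symmetry in the presence of defects, Electron. J. Probab. 19 (2014).
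\bibitem{LL} G.~Lauteri, S.~Luckhaus, Geometric rigidity estimates for incompatible fields in dimension $\ge3$, preprint, 2017.
\bibitem{LMP} J.~L.~Lebowitz, A.~Mazel, E.~Presutti, Liquid-vapor phase transitions for systems with finite-range interactions, J. Stat. Phys. 94 (1999).
\bibitem{Lew} M.~Lewin, Coulomb and Riesz gases: the known and the unknown, J. Math. Phys. 63 (2022).
\bibitem{MSZ} S.~M\"uller, L.~Scardia, C.~I.~Zeppieri, Geometric rigidity for incompatible fields and an application to strain-gradient plasticity, Indiana Univ. Math. J. 63 (2014).
\bibitem{MS} C.~B.~Muratov, T.~M.~Simon, Wigner crystallization in the plane, arXiv:2612.00414.
\bibitem{OAI} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026, github.com/openai/math.
\bibitem{OAI2} OpenAI, A radial continuum phase transition with algebraic decay, preprint, September 2026, github.com/openai/math.
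\bibitem{PS} S.~A.~Pirogov, Ya.~G.~Sinai, Phase diagrams of classical lattice systems, Theoret. and Math. Phys. 25 (1975).
\bibitem{Rue} D.~Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.
\bibitem{Rue71} D.~Ruelle, Existence of a phase transition in a continuous classical system, Phys. Rev. Lett. 27 (1971).
\bibitem{Tim} \'A.~Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\bibitem{Zah} M.~Zahradn\'ik, An alternate version of Pirogov--Sinai theory, Comm. Math. Phys. 93 (1984).
\end{thebibliography}

\end{document}
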